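\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
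\newcommand{\cZ}{\mathcal Z}
\newcommand{\sU}{\mathsf U}
\newcommand{\sE}{\mathsf E}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Nonlinear asymptotic stability of columnar vortices]{Nonlinear asymptotic stability of non-uniformly rotating columnar vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a columnar vortex is nonlinearly asymptotically stable for the 3D axisymmetric Euler equations if its Rayleigh discriminant is smooth, positive and nondecreasing, and differs from a constant by a symbol of order $-2$. Small, smooth and localized perturbations produce global solutions, which decay like $t^{-1}$ and scatter to solutions of the linearized system. This rate is attained. Such a result was known only for rigid rotation; for non-uniform rotation, decay had been obtained at the linear level by Miao, Ren and Zhang. The proof combines a null structure in physical space, a dispersive estimate that costs exactly one power of $|x|$, and a substitute for the broken scaling symmetry built from the distorted Fourier transform.
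\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the long-time behavior of the incompressible Euler equations on $\R^3$,
\begin{equation}\label{Euler}
\pa_t\bv+\bv\cdot\nabla\bv+\nabla p=0,\qquad \nabla\cdot\bv=0 .
\end{equation}
Classical solutions exist for a short time \cite{MB}, but they may become singular; see \cite{Elg,ABC}. A basic problem is therefore to find steady states near which solutions remain regular for all time and relax to equilibrium. In two dimensions, asymptotic stability is known for large classes of monotone shear flows \cite{BM,IJ,MZ}. In three dimensions it has been proved, to our knowledge, only for rigid rotation.

Rigid rotation is the simplest \emph{columnar vortex}. In cylindrical coordinates $(r,\theta,z)$, these steady states are
\begin{equation}\label{vortex}
\bu_s=r\Omega(r)\be_\theta,\qquad \nabla\times\bu_s=W(r)\be_z,\qquad W=2\Omega+r\Omega' .
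\end{equation}
Their oscillations were studied by Kelvin \cite{Kel}. Rayleigh \cite{Ray} found that centrifugal stability is decided by the sign of the discriminant
\[
V=2\Omega W=r^{-3}(r^4\Omega^2)' .
\]
For the linear theory of vortices with finite circulation, and for the history of the problem, we refer to Gallay and Smets \cite{GS1,GS2}.

\subsection{Main result}

We consider vortices that rotate rigidly at infinity, normalized by $\Omega(\infty)=\frac12$. In the co-rotating frame they are localized vortices subject to the Coriolis force, and their perturbations travel as inertial waves. If $\bv=\bu_s+\bu$ is axisymmetric, then \eqref{Euler} becomes
\begin{equation}\label{pert}
\pa_t\bu-2\Omega u^\theta\be_r+Wu^r\be_\theta+\bu\cdot\nabla\bu+\nabla\pi=0,\qquad\nabla\cdot\bu=0 .
\end{equation}

For $\Omega\equiv\frac12$, Guo, Huang, Pausader and Widmayer \cite{GHPW} obtained long lifespans. Guo, Pausader and Widmayer \cite{GPW} then proved global existence, $t^{-1}$ decay and scattering for small localized axisymmetric data, and X.~Ren and Tian \cite{RT} removed the symmetry assumption. Both \cite{GPW} and \cite{RT} point to general profiles $\Omega$ as the next problem, and \cite{RT} records that it is open even under axisymmetry. Miao, S.~Ren and Zhang \cite{MRZ} took the first step. They obtained $t^{-1}$ decay for the \emph{linearization} of \eqref{pert} when $V(0)>0$, $V'>0$ and $V=1-a_0r^{-3}+O(r^{-4})$, leaving the nonlinear problem open.

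We solve the nonlinear problem under the following hypotheses.
\begin{itemize}
\item[\textbf{(H1)}] $\Omega$ is a positive, smooth, even function of $r$, and $|\pa_r^j(\Omega-\frac12)|\le C_j\jb r^{-2-j}$ for all $j\ge0$.
\item[\textbf{(H2)}] $V'(r)\ge0$ for $r>0$.
\end{itemize}
Here $\jb a=(1+|a|^2)^{1/2}$. These hypotheses give $0<V(0)\le V\le1$ and $|\pa_r^j(1-V)|\lesssim\jb r^{-2-j}$. Also, $\Omega$ and $W$ are bounded below by positive constants. The decay is measured by the weight
\begin{equation}\label{weight}
\fm(t,x)=\frac1{\jb t}\Big(1+\frac{\jb r\jb x}{\jb t}\Big)^{-1/5},\qquad |x|^2=r^2+z^2 .
\end{equation}

\begin{theorem}\label{main}
There is an absolute even integer $N$ with the following property. If $\Omega$ satisfies \textup{\textbf{(H1)}} and \textup{\textbf{(H2)}}, there exist $\ep_0,C>0$ such that for every axisymmetric divergence-free Schwartz field $\bu_0$ with
\[
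\ep:=\|\jb x^N\bu_0\|_{H^N(\R^3)}\le\ep_0,
\]
the system \eqref{pert} has a unique global axisymmetric solution $\bu\in C^\infty([0,\infty);H^\infty(\R^3))$ with $\bu(0)=\bu_0$. Moreover:
\begin{enumerate}
\item \textup{(Decay)} For all $t\ge0$ and $x\in\R^3$,
\[
\sum_{j\le N/2}|\nabla^j\bu(t,x)|\le C\ep\,\fm(t,x)\le\frac{C\ep}{\jb t},\qquad \|\bu(t)\|_{H^N}\le C\ep\jb t^{C\ep}.
\]
\item \textup{(Scattering)} There is a solution $\bu_{\rm lin}$ of the linearization of \eqref{pert} such that
\[
\|\bu(t)-\bu_{\rm lin}(t)\|_{H^{N/2}}\le C\ep^2\jb t^{-1/25}.
\]
\item \textup{(Optimality)} Let $\bu_0=\delta\bar\bu$, where $\bar\bu$ is fixed and $\int_\R\bar u^\theta(r,z)\,dz\not\equiv0$. There is $c>0$ such that $\|\bu(t)\|_{L^\infty}\ge c\,\delta/t$ for all sufficiently small $\delta>0$ and all $t\ge1$.
\end{enumerate}
\end{theorem}

\begin{remark}
The vortex need not be close to rigid rotation. Let $V$ be any smooth even function that is positive and nondecreasing on $[0,\infty)$, with $|\pa_r^j(1-V)|\lesssim\jb r^{-2-j}$. Then $\Omega^2(r)=\int_0^1\tau^3V(\tau r)\,d\tau$ defines an admissible vortex with discriminant $V$. Thus the theorem covers every profile of \cite{MRZ} that is smooth at the axis and whose expansion at infinity can be differentiated. (The explicit example in \cite{MRZ} has $\Omega'(0)\neq0$, so it is not smooth at the axis.)

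The theorem also allows the slower tail $r^{-2}$, which occurs when the vortex has nonzero circulation in the rotating frame. An example is the Lamb--Oseen anticyclone
\[
W=1-ae^{-r^2},\qquad \Omega=\frac12-\frac a{2r^2}\big(1-e^{-r^2}\big),\qquad 0\le a<1 .
\]
This is the whole range permitted by Rayleigh's criterion for an anticyclone, apart from the endpoint $a=1$.
\end{remark}

\begin{remark}
By the symmetry $\bv\mapsto K\bv(Kt,x)$, every axisymmetric divergence-free Schwartz field $\bu_0$, however large, gives a global solution of \eqref{Euler} with datum $K\bu_s+\bu_0$ once $K$ is large. We have not optimized $N$ or the exponents $\frac15$ and $\frac1{25}$. We make no claim about non-axisymmetric perturbations.
\end{remark}

\subsection{Reformulation of the nonlinear system}

As in Hou and Li \cite{HL}, we divide the angular components by $r$ and regard the quotients as functions of
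\[
x=(y,z)\in\R^4\times\R,\qquad r=|y| .
\]
From now on $\nabla$, $\Delta$ and all function spaces refer to $\R^5$ unless $\R^3$ is indicated or the argument is $\bu$. Put $A=y\cdot\nabla_y=r\pa_r$ and $S=x\cdot\nabla=A+z\pa_z$. Define $\psi$, $\eta$ and $q$ by
\begin{equation}\label{unknowns}
u^r=-r\pa_z\psi,\quad u^z=(2+A)\psi,\quad u^\theta=rW\eta,\qquad q=\cK\psi,\quad \cK:=-V^{-1}\Delta .
\end{equation}
The angular vorticity is $\pa_zu^r-\pa_ru^z=rVq$. The material derivative is $D_t=\pa_t+b\cdot\nabla$, where
\[
b=\big(-y\,\pa_z\psi,\ (2+A)\psi\big),\qquad \nabla\cdot b=-2\pa_z\psi .
\]
The axisymmetric Euler equations read
\[
D_t\big(r^2(\Omega+W\eta)\big)=0,\qquad D_t(Vq)=\pa_z(\Omega+W\eta)^2 .
\]
Hence $w=(q,\eta)$ satisfies
\begin{equation}\label{system}
\pa_tw=\cL w+\cN,\qquad \cL w=(\pa_z\eta,\ \pa_z\cK^{-1}q),
\end{equation}
where $\cN=(F_1,F_2)$ is given by
\begin{equation}\label{nonlin}
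F_1=-b\cdot\nabla q+c_1q\,\pa_z\psi+c_2\eta\,\pa_z\eta,\qquad F_2=-b\cdot\nabla\eta+c_3\eta\,\pa_z\psi .
\end{equation}
The coefficients are $c_1=AV/V$, $c_2=W/\Omega$ and $c_3=2+AW/W$. They, as well as $V^{\pm1}$ and $W^{\pm1}$, remain bounded after any number of applications of $\nabla$ and $S$.

\subsection{Main ideas}

The rate $t^{-1}$ is not integrable, so the energy estimate tolerates no loss in it. For rigid rotation, \cite{GPW,RT} recover the sharp rate from the scaling symmetry and a delicate study of explicit bilinear Fourier multipliers. When $V$ is not constant, neither tool is available. Our argument has three parts, and it does not use the theorems of \cite{GPW,RT,MRZ}.

\subsubsection{Null structure in physical space}
The principal nonlinear term is the bracket $Af\,\pa_zg-\pa_zf\,Ag$. Since $S=A+z\pa_z$, either of its two derivatives can be replaced by $S$. This gains a full power of $\jb x$ (Lemma \ref{null}). The mechanism is in the spirit of the null condition \cite{Kla} and of its strong form for incompressible systems \cite{Lei}.

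\subsubsection{A dispersive estimate with one weight}
We show that one power of $\jb x$ in $L^2$, together with regularity under $\nabla$ and $S$, yields the pointwise bound $\fm$ (Proposition \ref{disp}). The idea of combining $S$ with an angular derivative in frequency comes from \cite{GPW}. What matters here is that our estimate spends exactly the weight that the null structure supplies, and that $\fm$ is much smaller than $t^{-1}$ outside a small region. As a result, the weighted norm of $\cN$ is integrable in time and Duhamel's formula closes the argument. No bilinear Fourier analysis is needed.

\subsubsection{Distorted Fourier transform and scaling}
As in \cite{MRZ}, we diagonalize $\cL$ by solving a Schr\"odinger equation with two parameters. In \cite{MRZ} the parameter plane is divided into seven regions. We can afford polynomial losses at high frequency, and then one bound on the Green's function, derived from \textbf{(H2)}, covers all parameters (Lemma \ref{green}).

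Dilation on the distorted Fourier side commutes exactly with $\cL$, and it differs from $S$ by an operator that loses a fixed number of derivatives (Proposition \ref{scaling}). This device is modeled on the transference identity of \cite{KST} and on \cite{DK}. We absorb the loss in the quasilinear energy estimate by counting $S$ as twenty derivatives.

\subsection{Notations}

Implicit constants may depend on $\Omega$ and on the number of derivatives. We write $\hat s=\min(s,1)$. We fix an even $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. Function spaces for the scalar unknowns consist of functions that are radial in $y$. For a smooth function $f$, set
\[
|f|_n(x)=\sum_{|\beta|+20j\le n}|\pa^\beta S^jf(x)| .
\]
Since $\pa_iS=(S+1)\pa_i$, changing the order of the vector fields gives an equivalent quantity.

We use Hardy's inequality in $\R^4$ and its dual,
\begin{equation}\label{hardy}
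\|f/r\|_{L^2}\le\|\nabla f\|_{L^2},\qquad \|f\|_{\dot H^{-1}}\le\|rf\|_{L^2}.
\end{equation}
In particular, multiplication by $c(y)$ is bounded on $\dot H^{\pm1}$ if $|c|+r|\nabla c|$ is bounded. We also use
\begin{equation}\label{sphere}
\sup_{0<\al<\pi}|g(\al)|^2\le\int_0^\pi\Big(\frac{|g|^2}{\sin^2\al}+|g'|^2\Big)\sin\al\,d\al .
\end{equation}
To see this, note that finiteness of the integral forces $\liminf_{\al\to0}|g|=0$, and that the integral dominates $2\int|g||g'|$.

The operator $\cK$ is self-adjoint and nonnegative for the inner product $(\cdot,\cdot)_V$ of $L^2(V\,dx)$, and it commutes with $\pa_z$. For $m\ge1$ let $\cH^m=(\dot H^{-1}\cap H^{m-1})\times H^m$. By elliptic regularity, an equivalent norm $\|\cdot\|_m$ on this space is given by the inner product
\[
(w,w')_m=\big((\cK^{-1}+\cK^{m-1})q,q'\big)_V+\big((1+\cK^m)\eta,\eta'\big)_V .
\]
For each of these inner products, $\cL$ is bounded and skew-adjoint.

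Given $w=(q,\eta)$, we always write $\psi=\cK^{-1}q\in\dot H^1$, and we set
\begin{gather*}
\sU_n[w]=\jb r\big(|\psi|_n+|\eta|_n\big),\qquad
\sE_n[w]=|\nabla\psi|_n+\jb r^{-1}|\psi|_n+|\eta|_n,\\
\cE_n(w)=\|\sE_n[w]\|_{L^2},\qquad
\|w\|_{X_n}=\big\|\jb x(|q|_n+|\eta|_n)\big\|_{L^2}.
\end{gather*}
From \eqref{unknowns} we have the pointwise bounds
\begin{equation}\label{basic}
|q|_n\lesssim\sE_{n+1},\qquad |b|_n\lesssim\jb r\sE_n\lesssim\sU_{n+1},\qquad |\nabla^n\bu|\lesssim\sU_{n+1}.
\end{equation}

Let $\cZ$ be the Fr\'echet space of those $w$ with $S^jw\in\cH^m$ for all $j$ and $m$. Let $\cX$ be the space of those $w$ with $\|w\|_{X_n}<\infty$ for all $n$. By \eqref{hardy}, $\cX\subset\cZ$. The identity $S^j(Vq)=-\Delta(S-2)^j\psi$ and \eqref{hardy} show that $\cL$ preserves $\cZ$, that every $\cE_n$ is a continuous norm on $\cZ$, and that
\begin{equation}\label{equiv}
\cE_n(w)\sim\sum_{20j<n}\|S^jw\|_{n-20j}\qquad\text{if }20\nmid n .
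\end{equation}

Section \ref{sec:main} deduces Theorem \ref{main} from two linear estimates. Section \ref{sec:ode} analyzes the Schr\"odinger equation. Sections \ref{sec:dft} and \ref{sec:disp} prove the two linear estimates. The appendix contains the local theory and a weighted Sobolev inequality.

\section{Proof of the main result assuming two linear estimates}\label{sec:main}

\subsection{The linear estimates}

\begin{proposition}\label{scaling}
For each $j\in\N$ there is a linear map $\Gamma_j:\cZ\to\bigcap_m\cH^m$ such that $\Gamma_j\cL=\cL\Gamma_j$ and
\[
\|\Gamma_jw-S^jw\|_m\lesssim\sum_{i<j}\|S^iw\|_{m+14(j-i)}\qquad\text{for all }m\ge1 .
\]
\end{proposition}

\begin{proposition}\label{disp}
For all $w\in\cX$, $n\in\N$, $t\in\R$ and $x\in\R^5$,
\[
\sU_n[e^{t\cL}w](x)\lesssim\fm(t,x)\,\|w\|_{X_{n+70}} .
\]
\end{proposition}

In the rest of this section we fix
\[
N=2\cdot10^6+2,\qquad N_1=\tfrac N2+1,\qquad N_2=N_1+92 .
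\]
We let $w\in C^1([0,t_*);\cZ)$ be the maximal solution given by Lemma \ref{local}, and we abbreviate $\sU_n=\sU_n[w(t)]$ and $\sE_n=\sE_n[w(t)]$.

\subsection{The null structure}

\begin{lemma}\label{null}
For every $n\in\N$ we have, pointwise,
\[
\jb x\big(|F_1|_n+|F_2|_n\big)\lesssim\sU_{n+20}\,\sE_{n+21}.
\]
\end{lemma}

\begin{proof}
Let $\cQ_1(f,g)=Af\,\pa_zg-\pa_zf\,Ag$ and $\cQ_2(f,g)=f\pa_zg$. Then
\begin{align*}
F_1&=-\cQ_1(\psi,q)-2\cQ_2(\psi,q)+c_1\cQ_2(q,\psi)+c_2\cQ_2(\eta,\eta),\\
F_2&=-\cQ_1(\psi,\eta)-2\cQ_2(\psi,\eta)+c_3\cQ_2(\eta,\psi).
\end{align*}
From $S=A+z\pa_z$ we get
\[
\cQ_1=Sf\,\pa_zg-\pa_zf\,Sg,\qquad z\cQ_1=Af\,Sg-Sf\,Ag,\qquad z\cQ_2=f\,(Sg-Ag).
\]
Since $|Af|_n\lesssim\jb r|f|_{n+1}$, the Leibniz rule gives, for $i=1,2$,
\[
\jb r|\cQ_i|_n+|z\cQ_i|_n\lesssim\jb r|f|_{n+20}|g|_{n+20}.
\]
Finally, $\pa^\beta S^j(zh)=z\pa^\beta(S+1)^jh+O(|h|_n)$ when $|\beta|+20j\le n$. Hence $|z||h|_n\lesssim|zh|_n+|h|_n$. The lemma follows from $\jb x\le\jb r+|z|$ and \eqref{basic}.
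\end{proof}

This estimate is bilinear. Together with Lemma \ref{sob}, it therefore shows that $\cN\in C([0,t_*);\cX)$.

\subsection{The energy estimate}

\begin{lemma}\label{energy}
Let $\cB(t)=\|\sU_{N_1}\|_{L^\infty}$. For $t<t_*$,
\[
\cE_N(w(t))\le C\,\cE_N(w(0))\exp\Big(C\int_0^t\cB(\tau)\,d\tau\Big).
\]
\end{lemma}

\begin{proof}
Write $\cE=\cE_N(w(t))$. For $20j<N$ put $m_j=N-20j\ge2$. If $n_1+n_2\le N+1$, the smaller of $n_1,n_2$ is at most $N/2$. So \eqref{basic} gives
\begin{equation}\label{product}
\|\jb r\sE_{n_1}\sE_{n_2}\|_{L^2}\lesssim\cB\cE\qquad\text{if }n_1,n_2\le N,\quad n_1+n_2\le N+1 .
\end{equation}

\emph{Step 1.} We claim that
\begin{equation}\label{Nlow}
\|S^j\cN\|_{m_j-1}\lesssim\cB\cE .
\end{equation}
By \eqref{nonlin}, \eqref{basic} and \eqref{product}, the $L^2$ norms of $|F_1|_{N-2}$ and $|F_2|_{N-1}$ are $O(\cB\cE)$. For the $\dot H^{-1}$ norm, write
\[
F_1=-\nabla\cdot(bq)+(c_1-2)q\,\pa_z\psi+c_2\eta\,\pa_z\eta .
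\]
Since $20j\le N-2$, \eqref{hardy} and \eqref{product} yield
\[
\|S^jF_1\|_{\dot H^{-1}}\lesssim\big\||bq|_{N-2}+r|q\,\pa_z\psi|_{N-2}+r|\eta\,\pa_z\eta|_{N-2}\big\|_{L^2}\lesssim\cB\cE .
\]

\emph{Step 2.} We claim that
\begin{equation}\label{Ntop}
|(S^j\cN,S^jw)_{m_j}|\lesssim\cB\cE^2 .
\end{equation}
By \eqref{Nlow}, it suffices to bound $(\cK^{m_j-1}S^jF_1,S^jq)_V$ and $(\cK^{m_j}S^jF_2,S^j\eta)_V$. We have $[S,b\cdot\nabla]=(Sb-b)\cdot\nabla$. Thus every term of the commutator $[\pa^\beta S^j,b\cdot\nabla]$ has lost at least one of the fields $\pa,S$ from the transported function. By \eqref{product},
\begin{align*}
\|\pa^\beta S^jF_1+b\cdot\nabla\pa^\beta S^jq\|_{L^2}&\lesssim\cB\cE\qquad(|\beta|\le m_j-1),\\
\|\pa^\beta S^jF_2+b\cdot\nabla\pa^\beta S^j\eta\|_{L^2}&\lesssim\cB\cE\qquad(|\beta|\le m_j).
\end{align*}
For real $f$ and $g$ we can write
\[
(\cK^mf,g)_V=\sum_{|\beta|,|\beta'|\le m}\int c_{\beta\beta'}\,\pa^\beta f\,\pa^{\beta'}g\,dx,
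\]
where $c_{\beta\beta'}=c_{\beta'\beta}$ are real and bounded with all their derivatives. By this symmetry,
\[
\sum_{\beta,\beta'}\int c_{\beta\beta'}(b\cdot\nabla\pa^\beta f)\,\pa^{\beta'}f\,dx
=-\frac12\sum_{\beta,\beta'}\int\nabla\cdot(c_{\beta\beta'}b)\,\pa^\beta f\,\pa^{\beta'}f\,dx .
\]
Since $\|b\|_{W^{1,\infty}}\lesssim\cB$, this proves \eqref{Ntop}.

\emph{Step 3.} Let $\cR_j=\Gamma_j-S^j$. For $i<j$ we have $m_j+14(j-i)\le m_i-1$. So Proposition \ref{scaling} and \eqref{Nlow} give
\[
\|\cR_jw\|_{m_j+1}\lesssim\sum_{i<j}\|S^iw\|_{m_i},\qquad\|\cR_j\cN\|_{m_j}\lesssim\cB\cE .
\]
The first bound, induction on $j$ and \eqref{equiv} show that $\sum_j\|\Gamma_jw\|_{m_j}^2\sim\cE^2$. Since $\cL$ is skew-adjoint and commutes with $\Gamma_j$,
\[
\frac12\frac d{dt}\|\Gamma_jw\|_{m_j}^2=\operatorname{Re}\Big[(S^j\cN,S^jw)_{m_j}+(S^j\cN,\cR_jw)_{m_j}+(\cR_j\cN,\Gamma_jw)_{m_j}\Big].
\]
The middle term is $O(\|S^j\cN\|_{m_j-1}\|\cR_jw\|_{m_j+1})$. Hence all three terms are $O(\cB\cE^2)$, and Gronwall's inequality applies.
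\end{proof}

\subsection{Proof of Theorem \ref{main}}

For $t_1<t_*$ define
\[
\mathcal M(t_1)=\sup_{0\le t\le t_1}\ \sup_{x}\ \fm(t,x)^{-1}\,\sU_{N_1}[w(t)](x).
\]
Since $\fm^{-1}\lesssim\jb t\jb x^{2/5}$, Lemmas \ref{local} and \ref{sob} show that $\mathcal M$ is finite and continuous, with $\mathcal M(0)\lesssim\ep$. Suppose that
\begin{equation}\label{boot}
\mathcal M(t_1)\le\ep_1,\qquad\text{where }\ep\le\ep_1\ll1 .
\end{equation}
We will show that $\mathcal M(t_1)\lesssim\ep+\ep_1^2$. Put $\vartheta=1/400$ and let $t\le t_1$. If $\ep_1$ is small, Lemma \ref{energy} gives
\begin{equation}\label{growth}
\cE_N(w(t))\lesssim\ep\jb t^{C\ep_1}\le\ep_1\jb t^\vartheta .
\end{equation}

\emph{Step 1. Decay of 92 further derivatives.} We claim that
\begin{equation}\label{interp}
\sU_{N_2}\lesssim\ep_1\jb t^\vartheta\,\fm^{1-\vartheta}.
\end{equation}
Let $f\in\{\psi,\eta\}$ and $N_1<|\beta|+20j\le N_2$. Since $N_1>25\cdot91$, one field $Z\in\{\pa_1,\dots,\pa_5,S\}$ occurs at least $92$ times in $\pa^\beta S^j$. Removing $92$ copies of it leaves an operator $\pa^{\beta'}S^{j'}$ with $|\beta'|+20j'\le N_1$. Moreover, $\pa^\beta S^j$ is a linear combination of the operators $Z^i\pa^{\beta'}S^{j'}$ with $i\le92$.

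Let $h(\tau)$, $0\le\tau\le1$, be the restriction of $\pa^{\beta'}S^{j'}f$ to the integral curve of $Z$ starting at $x$. Along this curve $\jb r$ and $\fm(t,\cdot)$ change only by bounded factors. Take $n=92/\vartheta=36800$, so that $N_1+20n\le N-25$. Then \eqref{boot}, \eqref{growth} and Lemma \ref{sob} give
\[
\jb r\|h\|_{C^0}\lesssim\ep_1\fm(t,x),\qquad\jb r\|h\|_{C^n}\lesssim\ep_1\jb t^\vartheta .
\]
The interpolation inequality $\|h\|_{C^{92}}\lesssim\|h\|_{C^0}^{1-\vartheta}\|h\|_{C^n}^\vartheta$ on $[0,1]$ proves \eqref{interp}.

\emph{Step 2. The nonlinearity is integrable in time.} By Lemma \ref{null},
\[
\|\cN(t)\|_{X_{N_1+70}}\lesssim\|\sU_{N_2}\sE_{N_2-1}\|_{L^2}.
\]
Let $\Sigma=\{x:\jb r\jb x\le\jb t^{5/4}\}$. On $\Sigma$ we have $r\le\jb t^{5/8}$ and $|z|\le\jb t^{5/4}/\jb r$. Therefore
\[
\int_\Sigma\jb r^{-2}dx\lesssim\int_0^{\jb t^{5/8}}r\,\frac{\jb t^{5/4}}{\jb r}\,dr\le\jb t^{15/8}.
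\]
By \eqref{basic} and \eqref{interp}, $\jb r\sE_{N_2-1}\lesssim\sU_{N_2}\lesssim\ep_1\jb t^{-1+2\vartheta}$. Thus
\[
\|\sU_{N_2}\sE_{N_2-1}\|_{L^2(\Sigma)}\lesssim\ep_1^2\jb t^{-\frac{17}{16}+4\vartheta}.
\]
Outside $\Sigma$ we have $\fm\le\jb t^{-21/20}$, so \eqref{growth} and \eqref{interp} give
\[
\|\sU_{N_2}\sE_{N_2-1}\|_{L^2(\Sigma^c)}\le\|\sU_{N_2}\|_{L^\infty(\Sigma^c)}\,\cE_N(w(t))\lesssim\ep_1^2\jb t^{-\frac{21}{20}+4\vartheta}.
\]
Since $4\vartheta=1/100$, we conclude that
\begin{equation}\label{Ndecay}
\|\cN(t)\|_{X_{N_1+70}}\lesssim\ep_1^2\jb t^{-26/25}.
\end{equation}

\emph{Step 3. Closing the bootstrap.} Duhamel's formula holds in every $\cH^m$, and hence pointwise with all derivatives. Proposition \ref{disp} and \eqref{Ndecay} give
\[
\sU_{N_1}[w(t)](x)\lesssim\ep\,\fm(t,x)+\ep_1^2\int_0^t\fm(t-\tau,x)\jb\tau^{-26/25}d\tau .
\]
The function $\jb t\,\fm(t,x)$ increases with $t\ge0$. So the integral is at most
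\[
\fm(t,x)\int_0^t\frac{\jb t}{\jb{t-\tau}}\jb\tau^{-26/25}d\tau\lesssim\fm(t,x).
\]
Hence $\mathcal M(t_1)\le C_1(\ep+\ep_1^2)$, where we may assume $C_1\ge1$ and $\mathcal M(0)\le C_1\ep$. Choose $\ep_1=3C_1\ep$ and $\ep_0$ small. By continuity, \eqref{boot} holds for every $t_1<t_*$. By \eqref{basic}, $\|\nabla\bu\|_{L^\infty}$ stays bounded, so $t_*=\infty$. Assertion (1) follows from \eqref{basic}, \eqref{boot}, \eqref{growth} and Lemma \ref{local}.

\emph{Step 4. Scattering.} By \eqref{hardy} and \eqref{Ndecay}, $\|\cN(t)\|_{N/2}\lesssim\ep^2\jb t^{-26/25}$. The group $e^{t\cL}$ is unitary on $\cH^{N/2}$, so we may define
\[
w_\infty=w(0)+\int_0^\infty e^{-\tau\cL}\cN(\tau)\,d\tau .
\]
Then $\|w(t)-e^{t\cL}w_\infty\|_{N/2}\lesssim\ep^2\jb t^{-1/25}$. The velocity associated with $e^{t\cL}w_\infty$ by \eqref{unknowns} is the required $\bu_{\rm lin}$.

\emph{Step 5. Optimality.} Let $\bar\eta=\bar u^\theta/(rW)$. Choose a radial $h\in C_c^\infty(\R^4\setminus\{0\})$ with $\int\bar\eta(x)h(y)\,dx=1$. For $K,t\ge1$ put $g(x)=h(y)\chi(z/(Kt))$. By \eqref{system},
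\[
\int\eta(t)g\,dx=\delta\int\bar\eta g\,dx-\int_0^t\!\!\int\psi\,\pa_zg\,dx\,d\tau+\int_0^t\!\!\int F_2\,g\,dx\,d\tau .
\]
The first term on the right is $\delta(1+O(K^{-1}))$. On the support of $\pa_zg$ we have $|\psi(\tau)|\lesssim\delta\jb\tau^{-4/5}(Kt)^{-1/5}$, and $\|\pa_zg\|_{L^1}\lesssim1$. So the second term is $O(\delta K^{-1/5})$. Since $\|\jb x^{-1}g\|_{L^2}\lesssim1$, the third term is $O(\delta^2)$ by \eqref{Ndecay}. Fixing $K$ large and then taking $\delta$ small, we obtain
\[
\frac\delta2\le\int\eta(t)g\,dx\lesssim Kt\,\|u^\theta(t)\|_{L^\infty}.
\]
This proves (3). \qed

\section{Global behavior of the Schr\"odinger equation}\label{sec:ode}

If $\la^2=\xi^2+k^2$, the function $r^{-3/2}\phi(\xi r)e^{ikz}$ solves $\cK f=\la^2f$ exactly when
\begin{equation}\label{ode}
-\phi''+Q\phi=\phi,\qquad Q(s;\xi,\la)=\frac3{4s^2}+\frac{\la^2}{\xi^2}\Big(1-V\Big(\frac s\xi\Big)\Big).
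\end{equation}
This is a rescaled form of the equation studied in \cite{MRZ}, whose spectral parameter is $c=k^2/\la^2$. In this section $\xi,\la>0$ are independent parameters and primes denote $\pa_s$. For $\kappa\in\N^2$ we write
\[
D^\kappa=(\xi\pa_\xi)^{\kappa_1}(\la\pa_\la)^{\kappa_2}\qquad\text{at fixed }s .
\]

We have $Q=s^{-2}\big(\frac34+\la^2v(s/\xi)\big)$, where $v(r)=r^2(1-V(r))\ge0$ and every $(r\pa_r)^jv$ is bounded. Together with \textbf{(H2)}, this gives, for some $M=C\jb\la\ge1$,
\begin{equation}\label{Q}
\begin{gathered}
Q'<0,\qquad\frac3{4s^2}\le Q\le\frac{M^2}{s^2},\qquad|Q'|\lesssim\frac{\jb\la^2}{s^3},\\
|D^\kappa Q|+s|D^\kappa Q'|\lesssim\frac{\la^2}{s^2}\quad(\kappa\neq0).
\end{gathered}
\end{equation}

We recall two standard consequences of Volterra iteration. First, the Jost solution
\[
f_+(s)=e^{is}+\int_s^\infty\sin(\tau-s)Q(\tau)f_+(\tau)\,d\tau
\]
is smooth in $(s,\xi,\la)$. The functions $D^\kappa(f_+-e^{is})$ and their $s$-derivatives are $O(1/s)$ at infinity, locally uniformly in the parameters. Second, there is a real solution of the form $s^{3/2}$ times a smooth function of $(s,\xi,\la)$ that is even in $s$ and equals $1$ at $s=0$. Every solution independent of it has size $s^{-1/2}$ near $0$.

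Being real, this regular solution is a nonzero multiple of
\begin{equation}\label{phi}
\phi=\overline{f_+}+\omega f_+,\qquad|\omega(\xi,\la)|=1 .
\end{equation}
Both the multiple and $\omega$ depend smoothly on $(\xi,\la)$. Evaluating the Wronskian at infinity gives
\begin{equation}\label{wronskian}
\phi f_+'-\phi'f_+=2i .
\end{equation}

\subsection{The Green's function}

\begin{lemma}\label{green}
For all $\xi,\la>0$ and $0<s\le\tau$,
\[
|\phi(s)|\lesssim\jb\la\,\hat s^{3/2},\qquad|\phi(s)f_+(\tau)|\lesssim\jb\la^2\,\hat s^{3/2}\,\hat\tau^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $s_0$ be the unique point where $Q=1$. Then $\sqrt3/2\le s_0\le M$.

The function $|f_+'|^2+(1-Q)|f_+|^2$ has derivative $-Q'|f_+|^2\ge0$ and tends to $2$ at infinity. Hence $|f_+'|\le\sqrt2$ on $[s_0,\infty)$ and $|f_+|\le2$ on $[2M,\infty)$. It follows that
\begin{equation}\label{outer}
|f_+|+|\phi|\lesssim M\qquad\text{on }[s_0,\infty).
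\end{equation}

Let $g$ be the unimodular multiple of $\phi$ that is real and positive near $0$. On $(0,s_0]$ we have $g''=(Q-1)g$ with $Q\ge1$, so $g$ is positive and increasing there. The function $g_0=s^{1/2}J_1(s)$ solves \eqref{ode} with potential $3/(4s^2)$, and $g_0\sim s^{3/2}$ on $(0,1]$. On $(0,\hat s_0]$,
\[
(g'g_0-gg_0')'=\Big(Q-\frac3{4s^2}\Big)gg_0\ge0,
\]
and $g'g_0-gg_0'$ vanishes at $0$. So $g/g_0$ is nondecreasing on that interval. These two monotonicity properties give
\begin{equation}\label{ratio}
\frac{g(s)}{g(\tau)}\lesssim\Big(\frac{\hat s}{\hat\tau}\Big)^{3/2}\qquad(0<s\le\tau\le s_0).
\end{equation}

The bounds \eqref{outer} and \eqref{ratio} prove the first assertion. They also prove the second when $\tau\ge s_0$. If $\tau<s_0$, we integrate $(f_+/\phi)'=2i\phi^{-2}$ over $[\tau,s_0]$ and obtain
\[
g(s)|f_+(\tau)|\le g(s)\frac{g(\tau)}{g(s_0)}|f_+(s_0)|+2\frac{g(s)}{g(\tau)}\int_\tau^{s_0}\frac{g(\tau)^2}{g(\sigma)^2}\,d\sigma .
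\]
The first term is $O(M^2\hat s^{3/2})$. By \eqref{ratio}, the integral is at most $C\int_\tau^{s_0}(\hat\tau/\hat\sigma)^3d\sigma\lesssim M\hat\tau$. So the second term is $O(M\hat s^{3/2}\hat\tau^{-1/2})$.
\end{proof}

\subsection{Dependence on the parameters}

Put
\[
\ell_0(\la)=\jb\la^5,\qquad\ell_j(\la)=\la^2\jb\la^{4j+3}\quad(j\ge1).
\]
In all cases $\ell_j\le\jb\la^{4j+5}$.

\begin{lemma}\label{amplitude}
There is a decomposition $\phi=a_+e^{is}+a_-e^{-is}$ such that, for $|\kappa|=j$ and $l=0,1,2$,
\begin{equation}\label{amp}
|(s\pa_s)^lD^\kappa a_\pm|\lesssim\ell_j\,\hat s,\qquad|\pa_sD^\kappa a_\pm|\lesssim\ell_j\jb s^{-2}.
\end{equation}
In particular, each of the functions $D^\kappa\phi$, $D^\kappa\phi'$ and $s^{-1}D^\kappa\phi$ has the form
\begin{equation}\label{form}
d_+(\xi,\la)e^{is}+d_-(\xi,\la)e^{-is}+O(\ell_j\jb s^{-1}),\qquad|d_\pm|\lesssim\ell_j .
\end{equation}
\end{lemma}

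\begin{proof}
We first prove, by induction on $j=|\kappa|$, that
\begin{equation}\label{Dphi}
|D^\kappa\phi|\lesssim\jb\la^{-4}\ell_j\,\hat s .
\end{equation}
For $j=0$ this follows from Lemma \ref{green}. For $j\ge1$, differentiating \eqref{ode} gives
\[
(-\pa_s^2+Q-1)D^\kappa\phi=h:=-\sum_{\kappa'\le\kappa,\ \kappa'\neq\kappa}\binom\kappa{\kappa'}D^{\kappa-\kappa'}Q\;D^{\kappa'}\phi .
\]
By \eqref{Q} and the inductive hypothesis, $|h|\lesssim\la^2\jb\la^{4j-3}\hat s\,s^{-2}$. By \eqref{wronskian}, the same equation is solved by
\[
\tilde\phi(s)=\frac i2f_+(s)\int_0^s\phi h\,d\tau+\frac i2\phi(s)\int_s^\infty f_+h\,d\tau .
\]
Lemma \ref{green} gives
\[
|\tilde\phi(s)|\lesssim\la^2\jb\la^{4j-1}\Big(\hat s^{-1/2}\int_0^s\frac{\hat\tau^{5/2}}{\tau^2}\,d\tau+\hat s^{3/2}\int_s^\infty\frac{\hat\tau^{1/2}}{\tau^2}\,d\tau\Big)\lesssim\jb\la^{-4}\ell_j\,\hat s .
\]
The difference $D^\kappa\phi-\tilde\phi$ solves \eqref{ode} and is bounded near $0$, so it is a multiple of $\phi$. At infinity, both $D^\kappa\phi$ and $\tilde\phi$ have the form $\mathrm{const}\cdot e^{is}+o(1)$. Since $\phi$ contains the term $e^{-is}$, the multiple is zero. This proves \eqref{Dphi}.

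Next let $\rho=D^\kappa(Q\phi)$, so that $D^\kappa\phi''+D^\kappa\phi=\rho$. By \eqref{Q} and \eqref{Dphi},
\[
|\rho|\lesssim\jb\la^{-2}\ell_j\,\hat s\,s^{-2},\qquad|D^\kappa\phi''|\lesssim\jb\la^{-2}\ell_j\,\hat s^{-1}.
\]
Interpolating with \eqref{Dphi} on $[s,s+\hat s]$ gives $|D^\kappa\phi'|\lesssim\jb\la^{-2}\ell_j$. Consequently $|\rho'|\lesssim\ell_js^{-2}$. Now define
\[
a_\pm=\tfrac12e^{\mp is}\big(\phi\mp i(1-\chi(s))\phi'\big).
\]
For $s\le2$, \eqref{amp} follows from the bounds just obtained; a third derivative of $\phi$ occurs only for $s\in[1,2]$, where $D^\kappa\phi'''=\rho'-D^\kappa\phi'$. For $s\ge2$ we have
\[
\pa_sD^\kappa a_\pm=\mp\tfrac i2e^{\mp is}\rho .
\]
So the first two derivatives of $D^\kappa a_\pm$ are $O(\ell_js^{-2})$, which proves \eqref{amp}. Finally, \eqref{form} follows by integrating the second bound in \eqref{amp} from infinity.
\end{proof}

\section{Distorted Fourier transform and the scaling field}\label{sec:dft}

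\subsection{Spectral calculus}

On the half-plane $\{(\xi,k):\xi>0\}$ we use polar coordinates $\xi=\la\sin\al$, $k=\la\cos\al$. We set
\[
d\nu=\frac{\xi\,d\xi\,dk}{8\pi^4}=\frac{\la^2\sin\al\,d\la\,d\al}{8\pi^4},\qquad\Lambda=\xi\pa_\xi+k\pa_k,\qquad\Theta=-\Lambda-4 .
\]
Thus $\Lambda$ is $\la\pa_\la$ at fixed $\al$. To a function $g(s;\xi,\la)$ we associate the kernel
\[
\Phi[g](x;\xi,k)=r^{-1}(\xi r)^{-1/2}g(\xi r;\xi,\la)\,e^{ikz}.
\]
Let $\phi_j=(D^{(1,0)}+D^{(0,1)})^j\phi$ and $\Phi_j=\Phi[\phi_j]$. These kernels are smooth in $(x,\xi,k)$, and $|\Phi_j|\lesssim\ell_j/r$ by \eqref{amp}. For smooth compactly supported $h$ and $g$, define
\[
T_jh=\int_{\R^5}\overline{\Phi_j}\,h\,dx,\qquad T_j^*g=\int\Phi_j\,g\,d\nu .
\]
The distorted Fourier transform is $\cF f=T_0(Vf)$. Its adjoint with respect to $L^2(V\,dx)$ and $L^2(\nu)$ is $\cF^*=T_0^*$.

\begin{lemma}\label{plancherel}
The map $\cF$ extends to an isometry from $L^2(V\,dx)$ to $L^2(\nu)$. For every bounded Borel function $G$,
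\[
\cF\,G(\cK,-i\pa_z)=G(\la^2,k)\,\cF .
\]
\end{lemma}

\begin{proof}
This is the usual application of Stone's formula; compare \cite{GZ,MRZ}. Take the Fourier transform in $z$ and multiply by $r^{3/2}$. Then $\cK$ becomes the direct integral of the operators
\[
\cK_k=V^{-1}\Big(-\pa_r^2+\frac3{4r^2}+k^2\Big)\qquad\text{on }L^2(\R^+,V\,dr),
\]
which are in the limit point case at both ends. Since $V\le1$, the quadratic form of $\cK_k-k^2$ is positive on nonzero functions. So the spectral measure is carried by $(k^2,\infty)$.

The resolvent kernel at $k^2+\xi^2$, with respect to $V\,dr$, is the product of the regular and Jost solutions divided by their Wronskian. Since $1-V$ is integrable, these solutions are continuous in $\xi$ on $\{\operatorname{Im}\xi\ge0,\ \xi\ne0\}$. By \eqref{wronskian}, the kernel extends continuously to $\xi>0$, with value
\[
\frac i{2\xi}\phi(\xi r)f_+(\xi r')\qquad(r\le r').
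\]
By \eqref{phi}, $\bar\phi=\bar\omega\phi$, so the imaginary part of this value is $(4\xi)^{-1}\phi(\xi r)\overline{\phi(\xi r')}$. For $h\in C_c^\infty(\R^+)$, Stone's formula now gives
\[
\big(G(\cK_k,k)h,h\big)_{L^2(V\,dr)}=\frac1{2\pi}\int_0^\infty G(k^2+\xi^2,k)\Big|\int_0^\infty\overline{\phi(\xi r)}\,h\,V\,dr\Big|^2d\xi .
\]
Integrating in $k$ and using $dx=2\pi^2r^3dr\,dz$, we get $G(\cK,-i\pa_z)=\cF^*G(\la^2,k)\cF$. The choice $G=1$ shows that $\cF$ is an isometry. Expanding the square then shows that $\|\cF G(\cK,-i\pa_z)f-G(\la^2,k)\cF f\|^2=0$.
\end{proof}

Direct differentiation gives $\Phi_{j+1}=(\Lambda-S-1)\Phi_j$. The operator $\Lambda-S-1$ commutes with $\la^{-2}\Delta$, and $-\la^{-2}\Delta\Phi_0=V\Phi_0$. Hence
\begin{equation}\label{helm}
-\Delta\Phi_j=\la^2\sum_{i\le j}\binom jiV_{j-i}\Phi_i,\qquad V_i:=(-A)^iV .
\end{equation}
The formal adjoints of $S$ and $\Lambda$ are $-S-5$ and $-\Lambda-3$. Integration by parts therefore gives
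\[
\Theta T_j=T_jS-T_{j+1},\qquad ST_j^*=T_j^*\Theta-T_{j+1}^* .
\]
By induction, for any constant $c$,
\begin{align}
(\Theta+c)^jT_0&=\sum_{i\le j}\binom ji(-1)^iT_i(S+c)^{j-i},\label{forward}\\
S^jT_0^*&=\sum_{i\le j}\binom ji(-1)^iT_i^*\Theta^{j-i}.\label{backward}
\end{align}

\subsection{Mapping properties}

Define
\[
\|g\|_Y^2=\|\xi^{-1}g\|_{L^2(\nu)}^2+\|\la^{-1}\pa_\al g\|_{L^2(\nu)}^2
=\frac1{8\pi^4}\iint\Big(\frac{|g|^2}{\sin^2\al}+|\pa_\al g|^2\Big)\sin\al\,d\al\,d\la .
\]
This norm contains no derivative in $\la$. So it does not increase when $g$ is multiplied by a function of $\la$ of modulus at most one.

\begin{lemma}\label{mapping}
For all $m\in\N$,
\begin{align}
\|\la^{-1}\jb\la^{m+1}T_jh\|_{L^2(\nu)}&\lesssim\|h\|_{H^{m+4j+10}}&&(j\ge1),\label{mapL2}\\
\|\jb\la^mT_jh\|_Y&\lesssim\|\jb xh\|_{H^{m+4j+10}}&&(j\ge0).\label{mapY}
\end{align}
\end{lemma}

\begin{proof}
It suffices to consider $h\in C_c^\infty$. Suppose that $g$ has the form \eqref{form}, and let $h_k(r)$ be the Fourier transform of $h$ in $z$. Then
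\[
\xi^{1/2}\int\overline{\Phi[g]}\,h\,dx=2\pi^2\int_0^\infty\overline{g(\xi r;\xi,\la)}\;r^{3/2}h_k(r)\,dr .
\]
Fix $k$ and divide by $\ell_j$. The two exponentials in \eqref{form} define bounded operators from $L^2(dr)$ to $L^2(d\xi)$, by Plancherel's theorem. The remainder has a kernel of size $O(\jb{\xi r}^{-1})$. It is bounded by Schur's test with the weights $r^{-1/2}$ and $\xi^{-1/2}$, because $\int_0^\infty\jb s^{-1}s^{-1/2}ds<\infty$. Integrating in $k$, we obtain
\begin{equation}\label{base}
\Big\|\ell_j^{-1}\int\overline{\Phi[g]}\,h\,dx\Big\|_{L^2(\nu)}\lesssim\|h\|_{L^2}.
\end{equation}
Next, $\xi^{-1}\Phi_j=r\,\Phi[\phi_j/s]$, and
\[
\la^{-1}\pa_\al\Phi_j=r\cos\al\;\Phi\Big[\phi_j'-\frac{\phi_j}{2s}+\frac{D^{(1,0)}\phi_j}s\Big]-iz\sin\al\;\Phi_j .
\]
So Lemma \ref{amplitude} and \eqref{base} give the case $l=0$ of the estimates
\begin{equation}\label{induct}
\|\jb\la^{2l-4j-9}T_jh\|_{L^2(\nu)}\lesssim\|h\|_{H^{2l}},\qquad\|\jb\la^{2l-4j-9}T_jh\|_Y\lesssim\|\jb xh\|_{H^{2l}} .
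\end{equation}
By \eqref{helm},
\[
\jb\la^2T_jh=T_j\big(h-\Delta(h/V)\big)-\sum_{i<j}\binom ji\la^2T_i(V_{j-i}h/V).
\]
This proves \eqref{induct} for all $j$ and $l$, by induction on $j$ and, for fixed $j$, on $l$.

Now choose $2l\in\{m+4j+9,\,m+4j+10\}$. This gives \eqref{mapY}, and \eqref{mapL2} in the region $\la\ge1$. In the region $\la\le1$, \eqref{mapL2} follows from \eqref{base}, because $\ell_j\lesssim\la^2$ there when $j\ge1$.
\end{proof}

If $|h|_n\in L^2$ for all $n$, the cutoffs $\chi(|x|/R)h$ converge to $h$ in each of these norms. So \eqref{forward} holds for such $h$, in the sense of distributions on $\{\xi>0\}$. Combining it with \eqref{mapY}, we get
\begin{equation}\label{FY}
\|\jb\la^m\Theta^l\cF f\|_Y\lesssim\big\|\jb x|f|_{m+20l+10}\big\|_{L^2}.
\end{equation}

\subsection{Proof of Proposition \ref{scaling}}

For $w=(q,\eta)\in\cZ$, set
\[
\Gamma_jw=\big(\cF^*(\Theta+1)^j\cF q,\ \cF^*\Theta^j\cF\eta\big).
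\]
We have $\cF^*T_0=V^{-1}$. So by \eqref{forward}, with $(f,c)=(q,1)$ or $(\eta,0)$, the components of $\Gamma_jw$ are
\[
V^{-1}(S+c)^j(Vf)+\sum_{i=1}^j\binom ji(-1)^i\cF^*T_i(S+c)^{j-i}(Vf).
\]
The first term differs from $S^jf$ by a combination of the functions $S^if$, $i<j$. The coefficients of this combination act boundedly on $\dot H^{-1}$ and on every $H^m$. For the remaining terms, Lemma \ref{plancherel} and \eqref{mapL2} give, for $i\ge1$ and $m\ge0$,
\[
\|\cF^*T_ih\|_{\dot H^{-1}\cap H^m}\lesssim\|\la^{-1}\jb\la^{m+1}T_ih\|_{L^2(\nu)}\lesssim\|h\|_{H^{m+14i}} .
\]
This proves the stated estimate.

Under $\cF$, the operator $\cL$ becomes $(g_1,g_2)\mapsto(ikg_2,\ ik\la^{-2}g_1)$. Since
\[
(\Theta+1)\circ k=k\,\Theta,\qquad\Theta\circ(k\la^{-2})=k\la^{-2}(\Theta+1),
\]
we obtain $\Gamma_j\cL=\cL\Gamma_j$. \qed

\section{Uniform dispersive estimates}\label{sec:disp}

\subsection{Estimate of the oscillatory integral}

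\begin{lemma}\label{osc}
For all $j\in\N$, $t\in\R$ and $x\in\R^5$ with $r>0$,
\[
r\,\big|T_j^*(e^{it\cos\al}\la^{-2}g)(x)\big|\lesssim\fm(t,x)\sum_{i\le2}\|\jb\la^{4j+14}\Lambda^ig\|_Y .
\]
\end{lemma}

\begin{proof}
Normalize the sum on the right to be $1$. For $\mu\in2^{\mathbb Z}$ let $g_\mu=(\chi(\la/\mu)-\chi(2\la/\mu))g$. By Lemma \ref{amplitude}, it suffices to bound the sum, over $\mu$ and over the two signs, of
\[
I_\mu=\iint e^{i\Psi}\,\mathsf a\,g_\mu\sin\al\,d\al\,d\la,\qquad\Psi=t\cos\al+\la h(\al).
\]
Here $h(\al)=z\cos\al\pm r\sin\al$, and
\[
\mathsf a=s^{-1/2}(D^{(1,0)}+D^{(0,1)})^ja_\pm\Big|_{s=\xi r}.
\]
Note that $h(\al)=|x|\cos(\al-\al_0)$ for some $\al_0$. Put
\[
R=\mu r,\qquad P=\mu|x|,\qquad\varpi(s)=\min(s^{1/2},s^{-1/2}).
\]

On functions of $(s;\xi,\la)$ evaluated at $s=\xi r$, the field $\Lambda$ acts as $s\pa_s+D^{(1,0)}+D^{(0,1)}$. The field $\sin\al\,\pa_\al$ acts as $\cos\al\,(s\pa_s+D^{(1,0)})$. So \eqref{amp} gives, on the support of $g_\mu$,
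\begin{equation}\label{symbol}
\sum_{i\le2}|\Lambda^i\mathsf a|+\sin\al\,|\pa_\al\mathsf a|\lesssim\jb\mu^{4j+13}\varpi(R\sin\al).
\end{equation}
By our normalization,
\begin{equation}\label{Bmu}
B_\mu:=\mu^{1/2}\jb\mu^{4j+13}\sum_{i\le2}\|\Lambda^ig_\mu\|_Y\lesssim\mu^{1/2}\jb\mu^{-1}.
\end{equation}
Let $\sigma=8\jb P/\jb t$. We split $I_\mu=I'+I''$ by inserting the factors $\chi(\sin\al/\sigma)$ and $1-\chi(\sin\al/\sigma)$, respectively.

\emph{The term $I'$.} For fixed $\al$ we integrate by parts twice in $\la$ if $\mu|h(\al)|\ge1$. By \eqref{sphere} and the Cauchy--Schwarz inequality,
\[
\int\sup_\al|\Lambda^ig_\mu|\,d\la\lesssim\mu^{1/2}\|\Lambda^ig_\mu\|_Y .
\]
Therefore \eqref{symbol} gives
\[
|I'|\lesssim B_\mu\int_{\sin\al\le2\sigma}\jb{P\cos(\al-\al_0)}^{-2}\frac{\sin\al}{\jb{R\sin\al}^{1/2}}\,d\al .
\]
The integral of the first factor over $(0,\pi)$ is $O(\jb P^{-1})$. The function $s\mapsto s\jb{Rs}^{-1/2}$ is increasing. Hence
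\begin{equation}\label{Ibound}
|I'|\lesssim B_\mu\min\big\{\jb P^{-1},\ \jb t^{-1}\jb{R\sigma}^{-1/2}\big\}.
\end{equation}

\emph{The term $I''$.} This term vanishes unless $\sigma<1$. In that case $|t|\ge\jb t/2\ge4\jb P$. On the support of the integrand we have $\sin\al\ge\sigma$, so $|t|\sin\al\ge4P$. Also $\la|h'|\le2P$ and $\la|h''|\le2P$. Hence
\[
|\pa_\al\Psi|\ge\tfrac12|t|\sin\al,\qquad|\pa_\al^2\Psi|\le2|t| .
\]
We integrate by parts once in $\al$, and then use \eqref{symbol} and the Cauchy--Schwarz inequality:
\begin{align*}
|I''|&\lesssim\frac{\jb\mu^{4j+13}}{\jb t}\iint_{\sin\al\ge\sigma}\varpi(R\sin\al)\Big(|\pa_\al g_\mu|+\frac{|g_\mu|}{\sin\al}\Big)d\al\,d\la\\
&\lesssim\frac{B_\mu}{\jb t}\Big(\int_{\sin\al\ge\sigma}\varpi(R\sin\al)^2\frac{d\al}{\sin\al}\Big)^{1/2}.
\end{align*}
The last integral is at most $C\int_{R\sigma}^\infty\min(1,s^{-2})\,ds\lesssim\jb{R\sigma}^{-1}$. Since $\jb P\le\jb t$ here, $I''$ also satisfies \eqref{Ibound}.

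\emph{Summation.} The minimum in \eqref{Ibound} is bounded by a constant times each of $\jb t^{-1}$, $(\jb tRP)^{-1/2}$ and $(\jb tP)^{-1/2}$. Therefore
\[
|I_\mu|\lesssim\frac{B_\mu}{\jb t}\Big(1+\frac{\jb RP}{\jb t}\Big)^{-1/2}\le\frac{B_\mu}{\jb t}\Big(1+\frac{\jb RP}{\jb t}\Big)^{-1/5}.
\]
We have $\jb t+\jb RP\gtrsim\hat\mu^2(\jb t+\jb r\jb x)$, so $|I_\mu|\lesssim B_\mu\,\hat\mu^{-2/5}\,\fm(t,x)$. By \eqref{Bmu}, the sum over $\mu$ converges.
\end{proof}

\subsection{Proof of Proposition \ref{disp}}

Write $w=(q_0,\eta_0)$ and $e^{t\cL}w=(q,\eta)$. By Lemma \ref{plancherel},
\[
\cF q\pm\la\cF\eta=e^{\pm it\cos\al}\big(\cF q_0\pm\la\cF\eta_0\big).
\]
Hence $\la^{-2}\cF q$ and $\cF\eta$ are linear combinations of the functions
\[
G=e^{\pm it\cos\al}\la^{-p}\cF f,\qquad p\in\{0,1,2\},\quad f\in\{q_0,\eta_0\}.
\]
The field $\Theta$ commutes with $e^{\pm it\cos\al}$, and $\Theta\circ\la^{-p}=\la^{-p}(\Theta+p)$. Also $\|\la^{-2}g\|_{L^1(\nu)}\lesssim\|\jb\la g\|_Y$. So \eqref{FY} shows that $\jb\la^m\Theta^lG\in L^1(\nu)$ for all $m$ and $l$.

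Since $|\Phi_i|\lesssim\ell_i/r$, all the integrals below converge absolutely and define locally square integrable functions. By cutting off and mollifying in $(\log\la,\al)$, the identities \eqref{helm} and \eqref{backward} may be applied to $G$, in the sense of distributions in $x$. Moreover $\eta=T_0^*\cF\eta$ and $\psi=T_0^*(\la^{-2}\cF q)$. For the latter, restrict the integral to $\la\ge\delta$ and let $\delta\to0$; the restricted integrals converge to $\psi$ in $\dot H^1$.

It remains to estimate $\pa^\beta S^jT_0^*G$ at a point $x$, for $|\beta|+20j\le n$. By \eqref{backward}, it suffices to estimate $\pa^\beta T_i^*\Theta^{j-i}G$ for $i\le j$. By \eqref{helm},
\[
-\Delta T_i^*g=\sum_{i'\le i}\binom i{i'}V_{i-i'}T_{i'}^*(\la^2g).
\]
We apply interior elliptic estimates repeatedly on shrinking balls, followed by the embedding $H^3\subset L^\infty$ in dimension five. This gives
\[
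|\pa^\beta T_i^*\Theta^{j-i}G(x)|\lesssim\sum_{i'\le i}\ \sum_{2m\le|\beta|+4}\big\|T_{i'}^*(\la^{2m}\Theta^{j-i}G)\big\|_{L^2(B(x,1))}.
\]
On $B(x,1)$ the weight $\fm(t,\cdot)$ is comparable to $\fm(t,x)$. The function $|y|^{-1}$ has $L^2$ norm $O(\jb r^{-1})$ on this ball. We may therefore apply Lemma \ref{osc} with $g=\la^{2m+2-p}(\Theta+p)^{j-i}\cF f$, and obtain
\[
\jb r\,|\pa^\beta T_i^*\Theta^{j-i}G(x)|\lesssim\fm(t,x)\sum_{l\le j-i+2}\|\jb\la^{|\beta|+4i+20}\Theta^l\cF f\|_Y .
\]
Finally,
\[
(|\beta|+4i+20)+20(j-i+2)+10\le n+70 .
\]
So by \eqref{FY} the last sum is $O(\|w\|_{X_{n+70}})$. This proves Proposition \ref{disp} and completes the proof of Theorem \ref{main}. \qed

\appendix

\section{Local theory and a weighted Sobolev inequality}

\begin{lemma}\label{local}
Let $\bu_0$ be an axisymmetric divergence-free Schwartz field. Then \eqref{pert} has a unique maximal axisymmetric solution $\bu\in C^\infty([0,t_*);H^\infty(\R^3))$. If $t_*<\infty$, then $\int_0^{t_*}\|\nabla\bu\|_{L^\infty}dt=\infty$. The corresponding $w$ belongs to $C^1([0,t_*);\cZ)$, we have $w(0)\in\cX$, and
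\[
\cE_N(w(0))+\|w(0)\|_{X_{N-1}}\lesssim\|\jb x^N\bu_0\|_{H^N(\R^3)}.
\]
Moreover, the correspondence \eqref{unknowns} satisfies $\|w\|_m\sim\|\bu\|_{H^m(\R^3)}$ for $m\ge1$.
\end{lemma}

\begin{proof}
With $\mathbb P$ the Leray projection, \eqref{pert} reads $\pa_t\bu+\mathbb P(\bu\cdot\nabla\bu+\mathbf M\bu)=0$, where
\[
\mathbf M(x)\bu=2\Omega\,\be_z\times\bu+r^{-1}\Omega'\,(x_1u_1+x_2u_2)\,\be_z\times x .
\]
By \textbf{(H1)}, every $\pa^\beta S^j\mathbf M$ is bounded. The classical energy method \cite[Chapter 3]{MB} therefore applies, with
\[
\frac d{dt}\|\bu\|_{H^m}\lesssim(1+\|\nabla\bu\|_{L^\infty})\|\bu\|_{H^m}.
\]
It gives existence, uniqueness and the continuation criterion. Axisymmetry is preserved by uniqueness.

The field $\bu_\tau(t,x)=e^{-\tau}\bu(t,e^\tau x)$ solves the same equation with coefficient $\mathbf M(e^\tau x)$ and datum $e^{-\tau}\bu_0(e^\tau x)$. These depend smoothly on $\tau$ in every $W^{m,\infty}$ and every $H^m$, respectively. The successive difference quotients in $\tau$ solve linear equations of the form
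\[
\pa_t\mathbf a+\mathbb P(\bu_\tau\cdot\nabla\mathbf a+\mathbf B\mathbf a)=\mathbf g .
\]
Here $\mathbf B$ is bounded in every $W^{m,\infty}$, and $\mathbf g$ is controlled in every $H^m$ by the quotients of lower order. The linear energy estimate shows, by induction, that $\tau\mapsto\bu_\tau$ is smooth with values in $C^1([0,t_1];H^m)$ for all $t_1<t_*$ and all $m$. Differentiating at $\tau=0$ gives $S^j\bu\in C^1([0,t_*);H^m)$ for all $j$ and $m$.

To pass to $\R^5$, let $\cJ f=rf(r,z)\be_\theta$, a vector field on $\R^3$. The horizontal Fourier transforms of $f$ and $\cJ f$ both reduce to the Hankel transform of order one of $rf$. Hence $\sqrt\pi\,\cJ$ is an isometry for the $H^m$ and $\dot H^{\pm1}$ norms. It commutes with multiplication by $\jb x$, and $S\cJ=\cJ(S+1)$. By \eqref{unknowns},
\[
\bu=\nabla\times\cJ\psi+\cJ(W\eta),\qquad\nabla\times(\nabla\times\cJ\psi)=\cJ(Vq).
\]
The two terms of $\bu$ are its even and odd parts under the reflection $x_2\mapsto-x_2$. So each obeys the same weighted Sobolev bounds as $\bu$. The remaining assertions follow.
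\end{proof}

\begin{lemma}\label{sob}
For $w\in\cZ$ and $n\in\N$, we have $\jb x^{1/2}\,\sU_n[w](x)\lesssim\cE_{n+25}(w)$.
\end{lemma}

\begin{proof}
Let $f$ be smooth and radial in $y$, with $f,Sf\in\dot H^1$. Write $r=\varrho\sin\al$ and $z=\varrho\cos\al$, and put $h=rf$. Then
\[
\frac{|h|}{\sin\al}+|\pa_\al h|\lesssim\varrho\,(|f|+r|\nabla f|),
\]
and $\varrho^2\sin\al\,d\varrho\,d\al$ is a constant multiple of $r^{-2}dx$. By \eqref{sphere} and \eqref{hardy},
\[
\int_0^\infty\sup_\al|h|^2\,d\varrho\lesssim\|\nabla f\|_{L^2}^2 .
\]
The same estimate applies to $Sh=r(S+1)f$. Integrating $\pa_\varrho(\varrho|h|^2)\le|h|^2+2|h||Sh|$ from $\varrho=0$, we obtain
\[
|f(x)|\lesssim|x|^{-1/2}r^{-1}\big(\|\nabla f\|_{L^2}+\|\nabla Sf\|_{L^2}\big).
\]
The function $|x|^{-1/2}r^{-1}$ has $L^2$ norm $O(\jb x^{-1/2}\jb r^{-1})$ on the unit ball centered at $x$. We apply the last bound to $f=\Delta^mS^j\psi$ and to $f=\Delta^mS^j\eta$. The lemma then follows from the interior estimate
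\[
|\pa^\beta g(x)|\lesssim\sum_{2m\le|\beta|+4}\|\Delta^mg\|_{L^2(B(x,1))}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster and M.~P.~Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.

\bibitem{BM} J.~Bedrossian and N.~Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. Inst. Hautes \'Etudes Sci. 122 (2015), 195--300.

\bibitem{DK} R.~Donninger and J.~Krieger, \emph{A vector field method on the distorted Fourier side and decay for wave equations with potentials}, Mem. Amer. Math. Soc. 241 (2016); arXiv:1307.2392.

\bibitem{Elg} T.~M.~Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. 194 (2021), 647--727.

\bibitem{GS1} T.~Gallay and D.~Smets, \emph{Spectral stability of inviscid columnar vortices}, Anal. PDE 13 (2020), 1777--1832.

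\bibitem{GS2} T.~Gallay and D.~Smets, \emph{On the linear stability of vortex columns in the energy space}, J. Math. Fluid Mech. 21 (2019), Paper No. 48.

\bibitem{GZ} F.~Gesztesy and M.~Zinchenko, \emph{On spectral theory for Schr\"odinger operators with strongly singular potentials}, Math. Nachr. 279 (2006), 1041--1082.

\bibitem{GHPW} Y.~Guo, C.~Huang, B.~Pausader and K.~Widmayer, \emph{On the stabilizing effect of rotation in the 3d Euler equations}, Comm. Pure Appl. Math. 76 (2023); arXiv:2010.10460.

\bibitem{GPW} Y.~Guo, B.~Pausader and K.~Widmayer, \emph{Global axisymmetric Euler flows with rotation}, Invent. Math. 231 (2023), 169--262.

\bibitem{HL} T.~Y.~Hou and C.~Li, \emph{Dynamic stability of the three-dimensional axisymmetric Navier--Stokes equations with swirl}, Comm. Pure Appl. Math. 61 (2008), 661--697.

\bibitem{IJ} A.~D.~Ionescu and H.~Jia, \emph{Non-linear inviscid damping near monotonic shear flows}, Acta Math. 230 (2023), 321--399.

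\bibitem{Kel} Lord Kelvin, \emph{Vibrations of a columnar vortex}, Philos. Mag. 10 (1880), 155--168.

\bibitem{Kla} S.~Klainerman, \emph{The null condition and global existence to nonlinear wave equations}, Lectures in Appl. Math. 23, Amer. Math. Soc., 1986, 293--326.

\bibitem{KST} J.~Krieger, W.~Schlag and D.~Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008), 543--615.

\bibitem{Lei} Z.~Lei, \emph{Global well-posedness of incompressible elastodynamics in two dimensions}, Comm. Pure Appl. Math. 69 (2016), 2072--2106.

\bibitem{MB} A.~J.~Majda and A.~L.~Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

\bibitem{MZ} N.~Masmoudi and W.~Zhao, \emph{Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. 199 (2024), 1093--1175.

\bibitem{MRZ} S.~Miao, S.~Ren and Z.~Zhang, \emph{Asymptotic linear stability of columnar vortices driven by Coriolis force}, arXiv:2603.17268.

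\bibitem{Ray} Lord Rayleigh, \emph{On the dynamics of revolving fluids}, Proc. Roy. Soc. London Ser. A 93 (1917), 148--154.

\bibitem{RT} X.~Ren and G.~Tian, \emph{Global solutions to the Euler--Coriolis system}, arXiv:2405.18390.

\end{thebibliography}

\end{document}
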